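\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\begin{document}

\title{Transitive algebras containing the bilateral shift or the direct sum of forward and backward shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Arveson proved in 1967 that a weakly closed transitive algebra containing the unilateral shift consists of all bounded operators. We show that this fails for the bilateral shift of multiplicity one. The example is explicit, and gives a short negative solution of the transitive algebra problem. We then determine when Arveson's theorem holds for the direct sum $S_E\oplus S_F^*$ of a forward and a backward shift: it holds exactly when one of $E,F$ is zero and the other is finite dimensional. As applications, the bilateral shift is the only cyclic unitary operator lying in a proper transitive algebra, and the dual of every compressed shift lies in such an algebra.
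\end{abstract}

\section{Introduction}

Write $L^2$ and $H^2$ for the Lebesgue and Hardy spaces of the unit circle $\mathbb{T}$, and $L^2_E$ and $H^2_E$ for their analogues with values in a separable complex Hilbert space $E$. Multiplication by $z$ is the bilateral shift $B_E$ on $L^2_E$ and the forward shift $S_E$ on $H^2_E$. When $E=\C$ we write $M_z$ and $S$. The algebra of bounded operators on a Hilbert space $H$ is $B(H)$, the projection onto a closed subspace $N$ is $P_N$, and $uv^*$ is the operator $h\mapsto\langle h,v\rangle u$.

All algebras in this paper are unital and closed in the weak operator topology. An algebra $\A\subset B(H)$ is \emph{transitive} if its only closed invariant subspaces are $\{0\}$ and $H$, and \emph{proper} if $\A\neq B(H)$. An operator has the \emph{transitive algebra property} if it lies in no proper transitive algebra.

Arveson \cite{Arveson} proved that a transitive algebra equals $B(H)$ if it contains either a maximal abelian selfadjoint algebra or the shift $S$. Nordgren \cite{Nordgren} extended the second result to shifts of finite multiplicity. Other positive results cover the Dirichlet shift \cite{Richter}, certain finite rank perturbations of $S$ \cite{Ansari}, and bundle shifts \cite{DX}; see also \cite[Chapter 8]{RR}. The bilateral shift falls between Arveson's two hypotheses: it is a unitary operator of multiplicity one, but the algebra it generates is only $H^\infty$. Bercovici, Douglas, Foias and Pearcy \cite[Proposition 3.5]{BDFP} showed that this algebra lacks the closability property on which Arveson's method rests. As far as we know, it has remained undecided whether $M_z$ has the transitive algebra property. Our first theorem shows that it does not.

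\begin{theorem}\label{thm1}
There is a proper transitive algebra on $L^2$ containing the bilateral shift $M_z$. The same holds for $B_E$ for every $E\neq\{0\}$.
\end{theorem}

Cutting one link of $M_z$ gives $S\oplus S^*$. C\^amara and Ross \cite{CR} asked for the invariant subspaces of this operator, and Timotin \cite{Timotin} found them. Gu and Luo \cite{GL} described those of $S_E\oplus S_F^*$ for all $E$ and $F$ by passing to the bilateral shift. Arveson's proof starts from just such a description for the multiples $S\oplus\cdots\oplus S$. It is therefore natural to ask whether his theorem extends to $S_E\oplus S_F^*$. We give a complete answer.

\begin{theorem}\label{thm2}
Let $E$ and $F$ be separable Hilbert spaces, not both zero. Then $S_E\oplus S_F^*$ has the transitive algebra property if and only if one of $E,F$ is zero and the other is finite dimensional.
\end{theorem}

The ``if'' part is the theorem of Arveson and Nordgren. The converse says, in particular, that $S\oplus S^*$ lies in a proper transitive algebra, although neither summand does.

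Proper transitive algebras were first found in 2026. OpenAI \cite{OpenAI} constructed a nonscalar operator with transitive commutant, and M\"uller and Tomilov \cite{MT} simplified the construction. The invariant subspace problem has since been answered negatively as well; see Badea \cite{Badea} for a proof and the history. The algebras obtained in this way commute with a nonscalar bounded operator. Such a transitive algebra cannot contain $M_z$, because the operator would be normal and its spectral subspaces would be invariant. Nor can it contain $S\oplus S^*$, because the operator would preserve $\ker(S\oplus S^*)$ and so have an eigenvector. Our proofs use no result from these papers. They do share two devices with them: an odometer appears in \cite{OpenAI}, and finite matrices repeated along growing periods appear in the construction presented in \cite{Badea}.

The paper is organized as follows. In Section 2 we attach an algebra to a subspace of $H\oplus H$ and recall the invariant subspaces of the bilateral shift. Section 3 proves Theorem \ref{thm1}; it is elementary and independent of the later sections. In Section 4 we construct a proper algebra containing $S_E\oplus S_F^*$ from the graph of a block Hankel operator, and in Section 5 we show that it is transitive. Section 6 completes the proof of Theorem \ref{thm2} and gives the applications. Sums in which a bilateral and a unilateral shift occur together are not settled here.

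\section{The algebra of a subspace of $H\oplus H$}

As in \cite{Arveson}, we detect proper algebras by invariant subspaces of $H\oplus H=H\otimes\C^2$. For a closed subspace $\M\subset H\otimes\C^2$, define the algebra
\[
\A(\M)=\{A\in B(H):(A\otimes I)\M\subset\M\}.
\]

\begin{lemma}\label{tensor}
Suppose $\A(\M)$ is proper and transitive, and let $H'\neq\{0\}$ be a Hilbert space. Then $\A(H'\otimes\M)$ is a proper transitive algebra on $H'\otimes H$. It contains $T\otimes A$ for all $T\in B(H')$ and $A\in\A(\M)$.
\end{lemma}

\begin{proof}
The last assertion is clear. A subspace invariant under $B(H')\otimes I$ has the form $H'\otimes N$. If it is also invariant under $I\otimes\A(\M)$, then $N$ is trivial. If $A\notin\A(\M)$, then $I\otimes A\notin\A(H'\otimes\M)$.
\end{proof}

We need the following classical theorem.

\begin{theorem}\label{helson}
(Beurling, Lax, Halmos, Helson and Lowdenslager; see \cite{Helson}) Let $\dim E<\infty$ and let $N$ be an invariant subspace of $B_E$. Then $N=UH^2_{\C^m}\oplus N_0$, where $0\le m\le\dim E$, $U(z):\C^m\to E$ is isometric a.e., and $N_0$ reduces $B_E$. If $N\subset H^2_E$, then $N_0=\{0\}$ and $U$ is analytic. If $E=\C$, then either $N=gH^2$ with $|g|=1$ a.e., or $N=1_\sigma L^2$ for a measurable set $\sigma$.
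\end{theorem}

\section{A proper transitive algebra containing $M_z$}

In this section $n_k=3^k$ and $s_k=n_1+\cdots+n_k$, so that $2s_k<n_{k+1}$. Let
\[
V_k=\begin{bmatrix}1&2^{-k}\bar z^{\,n_k}\\0&1\end{bmatrix}\quad(k\text{ odd}),\qquad
V_k=\begin{bmatrix}1&0\\2^{-k}\bar z^{\,n_k}&1\end{bmatrix}\quad(k\text{ even}).
\]
The products $U_k=V_k\cdots V_1$ converge uniformly on $\mathbb{T}$ to a function $U$ with $\det U=1$. Set
\[
\M_k=U_kH^2_{\C^2},\qquad \M=UH^2_{\C^2}.
\]
These subspaces are closed. Since $z\M\subset\M$ and $\bar z\M\not\subset\M$, the algebra $\A(\M)$ contains $M_z$ and is proper. The entries of $U_k$ and $U_k^{-1}$ are polynomials in $\bar z$ of degree at most $s_k$. Hence
\begin{equation}\label{sandwich}
z^{s_k}H^2_{\C^2}\subset\M_k\subset\bar z^{\,s_k}H^2_{\C^2}.
\end{equation}

\begin{lemma}\label{periodic}
If $A\in\A(\M_k)$ commutes with $M_z^{n_{k+1}}$, then $A\in\A(\M)$.
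\end{lemma}

\begin{proof}
We have $\M=W\M_k$, where $W=\lim_l V_l\cdots V_{k+1}$. The entries of $W$ are uniform limits of polynomials in $\bar z^{\,n_{k+1}}$. So $A\otimes I$ commutes with multiplication by $W$.
\end{proof}

\begin{lemma}\label{back}
For every integer $m$ there is $A\in\A(\M)$ with $Az^m=z^{m-1}$.
\end{lemma}

\begin{proof}
Choose an even $k$ with $|m|<s_{k-1}$, and write
\[
n=n_k,\quad s=s_k,\quad s'=s_{k-1},\quad U_k=\begin{bmatrix}a&b\\c&d\end{bmatrix}.
\]
Regard the elements of $\bar z^{\,j}H^2$ as meromorphic functions in the disk, and let $\ord$ be the order at $0$. Induction on the number of factors gives $\ord d=-s$ and $\ord b=-s'$. Thus $\chi=b/d$ has order $n$.

Let $x,y\in\bar z^{\,s}H^2$. Then $(x,y)\in\M_k$ if and only if $f=dx-by$ and $g=ay-cx$ have nonnegative order. The condition on $f$ says that $\ord(x-\chi y)\ge s$. It implies the condition on $g$, because $g=(y-cf)/d$. Let $Q$ be the space of formal Laurent series of order at least $-s$, modulo those of order at least $s$. By (\ref{sandwich}),
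\begin{equation}\label{graphQ}
\M_k=\{(x,y):x,y\in\bar z^{\,s}H^2,\ x=\chi y\text{ in }Q\}.
\end{equation}

Consider the series $\chi^jz^t$ with $j\ge-1$ and $-s'\le t<n-s'$. Their orders run once through the integers $\ge-s$. Those of order less than $s$ form a basis of $Q$, and the rest vanish in $Q$. For both $t=m$ and $t=m-1$, the basis vectors are those with $j=-1,0,1$, since $n>2s'$. Define $A_0$ on $Q$ by
\[
A_0(\chi^jz^m)=\chi^jz^{m-1}\qquad(j=-1,0,1),
\]
and by $A_0=0$ on the other basis vectors. Then $A_0$ commutes with multiplication by $\chi$.

Identify $Q$ with the span of $z^t$, $-s\le t<s$, and extend $A_0$ by zero to $L^2$. By (\ref{graphQ}), $A_0\in\A(\M_k)$. Since $n_{k+1}>2s$, the sum
\[
A=\sum_{j\in\mathbb{Z}}M_z^{\,jn_{k+1}}A_0M_z^{-jn_{k+1}}
\]
is an orthogonal direct sum of copies of $A_0$, and $Az^m=z^{m-1}$. The terms with $j>0$ have range in $z^sH^2$, and those with $j<0$ vanish on $\bar z^{\,s}H^2$. So $A\in\A(\M_k)$ by (\ref{sandwich}), and Lemma \ref{periodic} applies.
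\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{tensor} it suffices to show that $\A(\M)$ is transitive. Let $\omega^{n_{k+1}}=1$ and $R_\omega f(z)=f(\omega z)$. The operator $M_z^{s_k}R_\omega M_z^{s_k}$ commutes with $M_z^{n_{k+1}}$ and maps $\bar z^{\,s_k}H^2$ into $z^{s_k}H^2$. By (\ref{sandwich}) and Lemma \ref{periodic}, it belongs to $\A(\M)$.

Let $N$ be invariant under $\A(\M)$, and apply Theorem \ref{helson}. If $N=1_\sigma L^2$, then $\sigma$ is invariant under a dense group of rotations, so $N$ is trivial.

Suppose $N=gH^2$ with $|g|=1$, and let $h(z)=g(\omega z)\overline{g(z)}$. Invariance gives $z^{2s_k}h\in H^\infty$. Using $\bar\omega$ instead of $\omega$ gives $z^{2s_k}\bar h\in H^\infty$. So $h$ is a unimodular trigonometric polynomial, that is, $h=\lambda z^j$. The product of $h(\omega^iz)$ over $0\le i<n_{k+1}$ is $1$, and therefore $j=0$. Thus $g$ is an eigenvector of $R_\omega$ whenever the order of $\omega$ is a power of $3$. It follows that $g$ has only one nonzero Fourier coefficient, so $N=z^mH^2$ for some $m$. This contradicts Lemma \ref{back}.
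\end{proof}

\section{Algebras containing $S_E\oplus S_F^*$}

In this section and the next, $p=\dim E$ and $q=\dim F$ are finite and nonzero, and $r=p+q$. Let
\[
X=S_E\oplus S_F^*\quad\text{on}\quad H=H_+\oplus H_-,\qquad H_+=H^2_E,\quad H_-=H^2_F.
\]
We write $x_\pm$ for the components of $x\in H$, and regard $E\subset H_+$ and $F\subset H_-$ as the constant functions. Every operator commuting with a power of $X$ leaves $H_-$ invariant, so periodic operators alone no longer suffice.

We use integers $n_k$ with $16r\mid n_1$ and $16rn_k\mid n_{k+1}$, and put
\[
w_k=\frac{n_k}{4r},\qquad\rho_k=2^{-1/n_k},\qquad\pi_k(z)=z^{n_k}-\tfrac12 .
\]
The letter $C$ denotes constants depending only on $p,q$, and $K_k$ denotes constants depending only on $p,q,n_1,\dots,n_k$. Both may change from line to line. For each $k$, only finitely many constants $K_k$ occur below. We choose the $n_k$ recursively, so large that all these constants satisfy
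\begin{equation}\label{growth1}
K_k\le\log n_{k+1}\qquad(k\ge0),
\end{equation}
and so that
\begin{equation}\label{growth2}
32rj\sum_{t\ge w_j}(1+t)\rho_{j-1}^{\,t}\le n_j^{-2}\qquad(j\ge2).
\end{equation}

Fix orthonormal bases $e_1,\dots,e_p$ of $E$ and $e_{p+1},\dots,e_r$ of $F$. The vectors $u=z^te_i$ will be called \emph{monomials}, and $\deg u=t$. Let $P_k$ be the projection onto the span of the monomials of degree less than $w_k$. With $m_k=(n_1+\cdots+n_k)/r$, define the $k$th \emph{phase} of a monomial, an element of $\mathbb{Z}/n_k\mathbb{Z}$, by
\[
\varphi_k(z^te_i)=im_k+t\quad(i\le p),\qquad\varphi_k(z^te_i)=im_k-t\quad(i>p).
\]
Phases have three properties.
\begin{itemize}
\item[(P1)] $X$ sends each monomial to $0$ or to a monomial whose phase is larger by one.
\item[(P2)] $\varphi_{k+1}$ reduces to $\varphi_k$ modulo $n_k$.
\item[(P3)] $\varphi_k$ is one-to-one on the monomials of degree less than $w_k$.
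\end{itemize}
The first two are immediate. For (P3), note that if $i\ne i'$, then $(i-i')m_k$ is at distance at least $4w_k-2n_{k-1}\ge3w_k$ from $n_k\mathbb{Z}$ (with $n_0=0$).

For $\nu\in\mathbb{Z}/n_k\mathbb{Z}$, let $f_{k,\nu}$ be the sum of $\rho_k^{\deg u}u$ over the monomials $u\in H_+$ with $\varphi_k(u)=\nu$. Let $g_{k,\nu}$ be the corresponding sum in $H_-$. Define the Hankel operator
\[
J_k=\sum_\nu g_{k,\nu}f_{k,\nu}^*:H_+\to H_-,
\]
and extend it by zero on $H_-$.

\begin{lemma}\label{hankel}
The operator $J_k$ commutes with $X$, and with every operator that is diagonal in the monomials and whose entries depend only on $\varphi_k$. Moreover,
\[
\pi_k(X)J_k=0,\qquad\|J_k\|\le r,\qquad\|J_ke_1\|\ge\tfrac12,\qquad\|J_k^*e_r\|\ge\tfrac12 .
\]
\end{lemma}

\begin{proof}
We have $S_E^*f_{k,\nu}=\rho_kf_{k,\nu-1}$ and $S_F^*g_{k,\nu}=\rho_kg_{k,\nu+1}$. This gives $XJ_k=J_kX$ and $\pi_k(X)J_k=0$. The assertion about diagonal operators is clear. The families $f_{k,\nu}$ and $g_{k,\nu}$ are orthogonal, with $\frac14\le\|f_{k,\nu}\|^2\le\frac43p$ and $\frac14\le\|g_{k,\nu}\|^2\le\frac43q$. The norm estimates follow.
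\end{proof}

The setting is symmetric: $X^*$, $J_k^*$ and $-\varphi_k$ have the same properties with $H_+$ and $H_-$ interchanged.

Call an operator \emph{block diagonal} if it leaves both $H_+$ and $H_-$ invariant. For a sequence $Z=(Z_l)_{l\ge1}$ of operators on $H$, put
\[
\|Z\|_*=\sum_{u,v}\bigl(1+\max(\deg u,\deg v)\bigr)\sup_l|\langle Z_lu,v\rangle| ,
\]
where $u,v$ run over the monomials. For a single operator $A$, define $\|A\|_*$ by the same formula. The next lemma solves infinitely many commutator equations simultaneously.

\begin{lemma}\label{solve}
Let $Z=(Z_l)$ be a sequence of block diagonal operators with $\|Z\|_*<\infty$. Then there is a block diagonal operator $D$ such that $\|D\|\le C\|Z\|_*$ and
\[
[D,J_l]=[Z_l,J_l]\qquad\text{for all }l.
\]
If $Z_l=0$ for $l<k$, we can also arrange that $\|DP_k\|+\|P_kD\|\le Cn_k^{-1/2}\|Z\|_*$.
\end{lemma}

\begin{proof}
Say that $D$ \emph{solves $Z$ with remainder $Z'$} if $[Z_l-D,J_l]=[Z'_l,J_l]$ for all $l$, where $D$ and the $Z'_l$ are block diagonal. In Steps 1 and 2 we take $Z_l=x_l\,vu^*$, where $|x_l|\le1$ and $u,v$ are monomials in the same summand. By symmetry we may assume $u,v\in H_+$.

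\textbf{Step 1.} \emph{If $\deg u,\deg v<w_k$ and $x_l=0$ for $l<k$, then $Z$ is solved by an operator $D$ with $\|D\|\le8$ and $DP_k=P_kD=0$, with a remainder satisfying $\|Z'\|_*\le1/n_k$.}

Let $\Pi_l^u$ be the projection onto the span of all monomials in $H$ with the same $l$th phase as $u$. These projections decrease with $l$, by (P2). For $l\ge k$, choose $\sigma_l\in[n_l,2n_l)$ congruent to $\varphi_l(v)-\varphi_l(u)$, and set
\[
T_l=\rho_l^{\,\deg v-\deg u-\sigma_l}X^{\sigma_l}\Pi_l^u,\qquad
Q_l=(I-\Pi_{l+1}^v)T_l(I-\Pi_{l+1}^u).
\]
Then $\|T_l\|\le8$, $T_l$ commutes with $J_l$, and $J_lT_lu=J_lv$. Consequently
\begin{equation}\label{unit}
[vu^*,J_l]=[T_luu^*,J_l]=-[T_l(I-uu^*),J_l].
\end{equation}
The operator $Q_l$ commutes with $J_m$ for $m>l$. By (P1),
\[
Q_l=(\Pi_l^v-\Pi_{l+1}^v)T_l(\Pi_l^u-\Pi_{l+1}^u).
\]
So the $Q_l$ have orthogonal initial spaces and orthogonal ranges. Hence
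\[
D=-\sum_{l\ge k}x_lQ_l
\]
converges strongly and $\|D\|\le8$. By (P3), $Q_lP_l=P_lQ_l=0$, so $DP_k=P_kD=0$. From (\ref{unit}) we get $[Z_l-D,J_l]=[Y_l,J_l]$, where
\[
Y_l=x_l\bigl(Q_l-T_l(I-uu^*)\bigr)+\sum_{m>l}x_mQ_m
\]
and terms with index below $k$ are omitted.

Expand $Y_l$ in matrix units $v'(u')^*$, and let $t=\max(\deg u',\deg v')$. We claim that $t\ge w_j$, where $j=\max(k,l+1)$. For the units of $Q_m$ this was just noted. For a unit of $Q_l-T_l(I-uu^*)$, either $u'\neq u$ has the same $(l+1)$st phase as $u$, or $v'$ has the same $(l+1)$st phase as $v$. In the second case $v'\ne v$, since $\sigma_l>\deg v$. So the claim follows from (P3).

For a unit in $H_+$ we have $t=\deg v'$, and for a unit in $H_-$ we have $t=\deg u'$. Each row and column of $T_l$ and of $\sum_{m>l}x_mQ_m$ has at most one nonzero entry. Thus at most $2r$ units occur for each $t$, with coefficients of modulus at most $8$.

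For a unit in $H_+$, write $v'=z^{hn_l}v''$ with $\deg v''<n_l$. Then $J_lv'=2^{-h}J_lv''$, so replacing $v'$ by $2^{-h}v''$ does not change the commutator with $J_l$. For a unit in $H_-$, do the same with $u'$. Since $2^{-h}\le2\rho_l^{\,t}$, these replacements turn $Y_l$ into an operator $Z_l'$ with
\[
\|Z_l'\|_*\le32r\sum_{t\ge w_j}(1+t)\rho_l^{\,t}.
\]
Summing over $l$ and using (\ref{growth2}), we get $\|Z'\|_*\le\sum_{j\ge k}n_j^{-2}\le1/n_k$.

\textbf{Step 2.} \emph{For arbitrary $u,v$, let $t=\max(\deg u,\deg v)$. Then $Z$ is solved by an operator $D$ with $\|D\|\le C(1+t)^{1/2}$, with a remainder satisfying $\|Z'\|_*\le\frac12$.}

Let $j$ be the least index with $t<w_j/2$. If $j=1$, use Step 1. Otherwise let
\[
\psi=x_{j-1}+\pi_{j-1}\psi_0,
\]
where $\psi_0$ is the Lagrange polynomial taking the value $(x_l-x_{j-1})/\pi_{j-1}(\lambda)$ at each zero $\lambda$ of each $\pi_l$ with $l<j-1$. These values have modulus at most $8$. So the moduli of the coefficients of $\psi$ have sum at most $K_{j-2}$. By (\ref{growth1}) and $t\ge w_{j-1}/2$, this is at most $\log n_{j-1}\le C(1+t)^{1/2}$. Also $\deg\psi\le2n_{j-1}\le w_j/2$.

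Since $\psi\equiv x_l$ modulo $\pi_l$ for $l<j$, the operator $D_0=(\psi v)u^*$ satisfies $[D_0,J_l]=[Z_l,J_l]$ for $l<j$. It remains to solve the sequence equal to $0$ for $l<j$ and to $Z_l-D_0$ for $l\ge j$. This is a linear combination of sequences covered by Step 1 with $k=j$, and the moduli of the coefficients have sum at most $1+\log n_{j-1}$. The assertion follows.

\textbf{Step 3.} Expand a general $Z$ in matrix units and apply Step 2 to each. This solves $Z$ by an operator of norm at most $C\|Z\|_*$, with a remainder satisfying $\|Z'\|_*\le\frac12\|Z\|_*$. Iterating and summing gives an exact solution.

Finally suppose $Z_l=0$ for $l<k$. For the units with $t<w_k$, use Step 1 and then solve the remainder exactly; the latter costs at most $C\|Z\|_*/n_k$ in norm. For a unit with $t\ge w_k$, Step 2 followed by an exact solution of the remainder gives an operator of norm at most $C(1+t)^{1/2}\le Cn_k^{-1/2}(1+t)$. Adding these proves the last assertion.
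\end{proof}

We now define the algebras. Choose vectors $\xi_0,\xi_1,\xi_2$ that span $\C^2$ and have sum zero, and read their indices modulo $3$. Let $\tau_l$ be the idempotent on $\C^2$ with
\[
\tau_l\xi_{l+1}=\xi_{l+1},\qquad\tau_l\xi_{l+2}=0.
\]
Then $\tau_l\tau_{l+1}=0$ and $(I-\tau_{l+1})(I-\tau_l)=0$. Hence
\begin{equation}\label{tau}
\tau_l\tau_m=\alpha_{lm}\tau_l+\beta_{lm}\tau_m+\gamma_{lm}I,\qquad\alpha_{lm},\beta_{lm},\gamma_{lm}\in\{0,\pm1\}.
\end{equation}
Put $G_l=n_l^{-2}J_l$. For $1\le j\le k\le\infty$ with $j$ finite, let $\M_{j,k}$ be the graph of the Hankel operator
\[
\Gamma_{j,k}=\sum_{j\le l<k}G_l\otimes\tau_l:H_+\otimes\C^2\to H_-\otimes\C^2 .
\]
Write $\A_{j,k}=\A(\M_{j,k})$ and $\A_j=\A_{j,\infty}$. With $\Gamma=\Gamma_{j,k}$, and suppressing the factors $\otimes I$,
\begin{equation}\label{riccati}
\begin{bmatrix}a&b\\c&d\end{bmatrix}\in\A_{j,k}\quad\Longleftrightarrow\quad c+d\Gamma-\Gamma a=\Gamma b\Gamma .
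\end{equation}
Thus $\A_j$ contains $X$. It is proper, since it contains no operator with $a=b=d=0$ and $c\neq0$. Note that $\A_{k,k}$ consists of the operators with $c=0$.

\begin{proposition}\label{extend}
Let $j\le k<\infty$, and let $A\in\A_{j,k}$ have blocks $a,b,c,d$ and satisfy $\|A\|_*<\infty$. There is an operator $\widetilde A=A+\Delta\in\A_j$, with the same upper right block as $A$, such that
\[
\|\Delta\|\le C\|A\|_*,\qquad\|\Delta P_k\|+\|P_k\Delta\|\le Cn_k^{-1/2}\|A\|_* .
\]
If $j=k$ and $a=d=0$, then $\|\Delta\|\le Cn_k^{-1}\|A\|_*$.
\end{proposition}

\begin{proof}
Let $\sum'$ denote summation over the pairs $l,m\ge j$ with $\max(l,m)\ge k$. We take $\Delta=D+c'$, where $D$ is block diagonal and
\[
c'={\sum}'\gamma_{lm}G_lbG_m:H_+\to H_-,\qquad\|c'\|\le Cn_k^{-2}\|A\|_*.
\]
Subtract equation (\ref{riccati}) for $A$ from the one required of $\widetilde A$. What remains is
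\begin{equation}\label{need}
c'\otimes I+\sum_{l\ge k}[a\oplus d,G_l]\otimes\tau_l+\sum_{l\ge j}[D,G_l]\otimes\tau_l={\sum}'G_lbG_m\otimes\tau_l\tau_m .
\end{equation}
Put $Y_{lm}=(-\alpha_{lm}bG_m)\oplus(\beta_{ml}G_mb)$. By (\ref{tau}), the right side of (\ref{need}) equals
\[
c'\otimes I+{\sum}'[Y_{lm},G_l]\otimes\tau_l .
\]
So it suffices to have $[D,J_l]=[Z'_l+Z''_l,J_l]$ for all $l$, where
\[
Z'_l=\sum_{m\ge k}Y_{lm}\quad(l\ge j),\qquad Z''_l=\sum_{j\le m<k}Y_{lm}-(a\oplus d)\quad(l\ge k),
\]
and all other terms of $Z'$ and $Z''$ are zero.

We have $\sum_u(1+\deg u)|\langle f_{m,\nu},u\rangle|\le4pn_m$, and similarly for $g_{m,\nu}$. Therefore $\|bG_m\|_*+\|G_mb\|_*\le Cn_m^{-1}\|A\|_*$. It follows that
\[
\|Z'\|_*\le Cn_k^{-1}\|A\|_*,\qquad\|Z''\|_*\le C\|A\|_* .
\]
Apply the first part of Lemma \ref{solve} to $Z'$ and the second part to $Z''$. If $j=k$ and $a=d=0$, then $Z''=0$, which gives the last assertion.
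\end{proof}

We record two more sources of operators in these algebras. First, if $\omega^{n_k}=1$, the diagonal unitary $R_\omega u=\omega^{\varphi_k(u)}u$ belongs to $\A_k$, by Lemma \ref{hankel} and (P2). Both $R_\omega|H_+$ and $R_\omega^*|H_-$ have the form $h(z)\mapsto\Omega h(\omega z)$ with a constant unitary $\Omega$. Second, define finite Blaschke products
\[
\theta_l=\frac{z^{n_l}-1/2}{1-z^{n_l}/2},\qquad\theta_{j,k}=\prod_{j\le l<k}\theta_l,\qquad\Theta_k=\theta_{1,k}.
\]
They have real Taylor coefficients. Since $\theta_l(X)J_l=0$, the operator $\theta_{j,k}(X)\otimes I$ maps each of $\M_{j,\infty}$ and $\M_{k,\infty}$ into the other. Hence
\begin{equation}\label{link}
\theta_{j,k}(X)\,\A_k\,\theta_{j,k}(X)\subset\A_j .
\end{equation}

\section{Invariant subspaces of the algebra $\A_1$}

Following the idea of \cite[Section 3]{GL}, we pass to the bilateral shift. Embed $H$ in $L^2_{E\oplus F}$ by the identity on $H_+$ and by $z^tf\mapsto\bar z^{\,t+1}f$ on $H_-$. Then $\phi(X)$ is the compression to $H$ of multiplication by $\phi$, for every $\phi$ analytic on the closed disk. If $N$ is invariant under $X$, then $\widetilde N=N\oplus H^2_F$ is invariant under the bilateral shift, and
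\[
H^2_F\subset\widetilde N\subset H^2_E\oplus L^2_F .
\]
The first lemma holds for invariant subspaces of $X$ in general.

\begin{lemma}\label{det}
Let $N$ be an invariant subspace of $X$ with $N\cap H_-=\{0\}$ and $N^\perp\cap H_+=\{0\}$. Put $\alpha=\|P_{N^\perp}|E\|$ and $\beta=\|P_N|F\|$. Then
\[
\alpha^2\le q\beta^2,\qquad\beta^2\le p\alpha^2 .
\]
Moreover, for $e\in E$ the function $P_Ne\in L^2_{E\oplus F}$ is bounded by $\|e\|$ a.e.
\end{lemma}

\begin{proof}
Write $\widetilde N=UH^2_{\C^m}\oplus N_0$ as in Theorem \ref{helson}. The reducing part $N_0$ lies in $\bigcap_nz^n(H^2_E\oplus L^2_F)=L^2_F$. By the first hypothesis $\widetilde N\cap L^2_F=H^2_F$, so $N_0=\{0\}$.

Let $U_E$ and $U_F$ be the $E$ and $F$ components of $U$. Then $U_E$ is analytic, and $U_EH^2_{\C^m}$ is dense in $H^2_E$ by the second hypothesis. So the range of $U(z)$ projects onto $E$ a.e. It also contains $F$. Hence $U(z)$ is unitary and $m=r$.

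Since $H^2_F\subset UH^2_{\C^r}$, the entrywise conjugate $V=\overline{U_F}$ is analytic. Also $VH^2_{\C^r}$ is dense in $H^2_F$. Indeed, if $g\in H^2_F$ is orthogonal to it, then $U_F^*\,\bar z\bar g$ is analytic. So $\bar z\bar g\in\widetilde N\cap L^2_F=H^2_F$, and $g=0$.

Let $\delta=\det U$. By Jacobi's identity for the minors of a unitary matrix, each maximal minor of $U_E$ is $\pm\delta$ times the complementary maximal minor of $V$. Choose polynomial matrices $\Lambda_n$ with $U_E\Lambda_n\to I$ in $L^2$. By the Cauchy--Binet formula, $\bar\delta\det(U_E\Lambda_n)\in H^\infty$. These functions tend to $\bar\delta$ in $L^{2/p}$, so $\bar\delta\in H^{2/p}\cap L^\infty=H^\infty$. The same argument with $V$ gives $\delta\in H^\infty$. Thus $\delta$ is a unimodular constant. Evaluating the minors at $0$ and using Cauchy--Binet again, we obtain
\[
\det\bigl(U_E(0)U_E(0)^*\bigr)=\det\bigl(V(0)V(0)^*\bigr).
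\]

For $e\in E$ we have $P_Ne=P_{\widetilde N}e=U\,U_E(0)^*e$, which proves the last assertion. For $f\in F$ we have $\|P_{N^\perp}f\|=\|P_{\widetilde N^\perp}\bar zf\|=\|V(0)^{tr}f\|$. So the identity above says that
\[
\det(I_E-P_EP_{N^\perp}|E)=\det(I_F-P_FP_N|F).
\]
The left side lies between $1-p\alpha^2$ and $1-\alpha^2$. The right side lies between $1-q\beta^2$ and $1-\beta^2$. The two inequalities follow.
\end{proof}

\begin{lemma}\label{rigid}
Let $N$ be a nontrivial invariant subspace of $\A_1$. Let $W$ be the closure of $P_{H_+}N$, and $W'$ the closure of $P_{H_-}N^\perp$. Then $\Theta_kH^2_E\subset W$ and $\Theta_kH^2_F\subset W'$ for all large $k$.
\end{lemma}

\begin{proof}
We treat $W$. The proof for $W'$ is the same, with $N^\perp$ and the adjoints of the operators used below.

We first show that no unit vector $e\in E$ is orthogonal to $N$. Suppose one is. For a polynomial $g\in H_+$, let $A=e(\Theta_kg)^*\in\A_{k,k}$. Then $\|A\|_*\le c_gK_{k-1}$, where $c_g$ does not depend on $k$. By Proposition \ref{extend} and (\ref{growth1}), there is $\widetilde A\in\A_k$ with $\|\widetilde A^*e-\Theta_kg\|\to0$ as $k\to\infty$. By (\ref{link}), $N^\perp$ contains
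\[
\Theta_k(0)^{-1}\bigl(\Theta_k(X)\widetilde A\,\Theta_k(X)\bigr)^*e=\Theta_k(X)^*\widetilde A^*e ,
\]
and this vector tends to $g$. Hence $N\subset H_-$. Being nonzero and invariant under $S_F^*$, the space $N$ contains a vector $x$ with nonzero constant term $f$. Apply Proposition \ref{extend} to $ef^*\in\A_{1,1}$. The resulting operator in $\A_1$ sends $x$ to a vector whose $H_+$ component is $\|f\|^2e\neq0$. This is a contradiction.

By Theorem \ref{helson}, $W=\Psi H^2_{\C^m}$ with $\Psi$ analytic and isometry-valued. By what we just proved, $\Psi(0)$ is onto. So $m=p$, $\det\Psi(0)\neq0$ and $(\det\Psi)H_+\subset W$. The weak$^*$ closed ideal $\{\phi\in H^\infty:\phi H_+\subset W\}$ is therefore generated by an inner function $\mu$ with $\mu(0)\ne0$.

If $\omega^{n_k}=1$, the block diagonal operator $\Theta_k(X)R_\omega\Theta_k(X)$ lies in $\A_1$ and so leaves $W$ invariant. Hence
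\begin{equation}\label{divide}
\mu(z)\quad\text{divides}\quad\Theta_k(z)\,\Theta_k(\omega z)\,\mu(\omega z).
\end{equation}
It follows that the singular measure of $\mu$ is invariant under a dense group of rotations, so it is zero.

Let $\lambda$ be a zero of $\mu$. Suppose that for every $k$ its multiplicity exceeds its multiplicity as a zero of $\Theta_k$. Then (\ref{divide}) gives $\mu$ at least $n_k-\deg\Theta_k$ zeros on the circle $|z|=|\lambda|$ for every $k$, which is impossible. So $\lambda$ is a simple zero of $\mu$ and a zero of some $\theta_l$. Since $\Theta_l$ has no zeros on $|z|=\rho_l$, (\ref{divide}) with $k=l$ shows that $\theta_l$ divides $\mu$. Thus $\mu$ is, up to a constant, a product of distinct factors $\theta_l$. There are only finitely many, because $|\theta_l(0)|=\frac12$ and $\mu(0)\neq0$.
\end{proof}

We can now prove the main case of Theorem \ref{thm2}.

\begin{theorem}\label{finite}
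If $E$ and $F$ are nonzero and finite dimensional, then $\A_1$ is a proper transitive algebra containing $S_E\oplus S_F^*$.
\end{theorem}

\begin{proof}
Only transitivity remains to be shown. Suppose $N_1$ is a nontrivial invariant subspace of $\A_1$. Define $N_{k+1}$ recursively as the closed span of $\A_{k+1}\theta_k(X)N_k$. Then $N_k$ is invariant under $\A_k$. By (\ref{link}), for $j\le k$,
\begin{equation}\label{chain}
\theta_{j,k}(X)N_j\subset N_k,\qquad\theta_{j,k}(X)N_k\subset N_j,\qquad\theta_{j,k}(X)^*N_j^\perp\subset N_k^\perp .
\end{equation}

\textbf{Step 1.} \emph{For all large $k$ and all unit vectors $e\in E$, $f\in F$,}
\begin{equation}\label{close}
\|P_{N_k^\perp}e\|+\|P_{N_k}f\|\le Cn_k^{-1/2}.
\end{equation}

By Lemma \ref{rigid} and (\ref{chain}), the closure of $P_{H_+}N_k$ contains $\Theta_k^2H_+$ for large $k$. It is invariant under $R_\omega$ for $\omega=\exp(2\pi i/n_k)$, so it also contains $\Theta_k(\omega z)^2H_+$. The Blaschke products $\Theta_k(z)$ and $\Theta_k(\omega z)$ have no common zero. So this closure is $H_+$, that is, $N_k^\perp\cap H_+=\{0\}$. Similarly $N_k\cap H_-=\{0\}$. Thus Lemma \ref{det} applies to $N_k$.

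By Proposition \ref{extend}, $ef^*$ is within $C/n_k$ of an element of $\A_k$. Therefore
\[
\|P_{N_k^\perp}e\|\,\|P_{N_k}f\|=\|P_{N_k^\perp}ef^*P_{N_k}\|\le C/n_k .
\]
In the notation of Lemma \ref{det}, $\alpha\beta\le C/n_k$. Since $\alpha$ and $\beta$ are comparable, (\ref{close}) follows.

Now fix a large $k$, and put
\[
k'=k+3,\quad\theta=\theta_{k,k'},\quad\varepsilon=n_{k'}^{-1/2},\quad x=P_{N_k}e_1,\quad y=P_{N_k^\perp}e_r .
\]
Let $\K=(H^2_E\ominus\theta H^2_E)\oplus(H^2_F\ominus\theta H^2_F)$. This is a finite dimensional space of rational functions determined by $n_k,n_{k+1},n_{k+2}$. Hence $\|(I-P_{k'})P_\K\|\le K_{k+2}\varepsilon$, and $\|A\|_*\le K_{k+2}\|A\|$ whenever $A=P_\K AP_\K$.

\textbf{Step 2.} \emph{If $A\in\A_{k,k'}$ and $A=P_\K AP_\K$, then}
\begin{equation}\label{small}
|\langle Ax,y\rangle|\le K_{k+2}\,\varepsilon\,\|A\| .
\end{equation}

By Lemma \ref{det}, $x$ is bounded by $1$ a.e. as an element of $L^2_{E\oplus F}$. For $h\in H$, the numbers $\langle X^s\theta(X)x,h\rangle$ are Fourier coefficients of $\theta(z)\langle x(z),h(z)\rangle$. So their squared moduli have sum at most $\|h\|^2$. Since $\theta(X)x\in N_{k'}$, estimate (\ref{close}) for $k'$ gives
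\[
\|\theta(S_F)^*x_-\|^2=\sum_{i>p}\sum_{s\ge0}|\langle X^s\theta(X)x,P_{N_{k'}}e_i\rangle|^2\le C\varepsilon^2 .
\]
Likewise $e_1-x$ is bounded by $2$ a.e., and $\theta(X)^*(e_1-x)\in N_{k'}^\perp$. So
\[
\|\theta(S_E)^*(e_1-x_+)\|^2=\sum_{i\le p}\sum_{s\ge0}|\langle X^{*s}\theta(X)^*(e_1-x),P_{N_{k'}^\perp}e_i\rangle|^2\le C\varepsilon^2 .
\]
These two estimates say that $\dist(x-e_1,\K)\le C\varepsilon$. Hence $\|(I-P_{k'})x\|\le K_{k+2}\varepsilon$.

Let $A+\Delta\in\A_k$ be given by Proposition \ref{extend}. Since $x\in N_k$ and $y\perp N_k$,
\[
|\langle Ax,y\rangle|=|\langle\Delta x,y\rangle|\le\|\Delta P_{k'}\|+\|\Delta\|\,\|(I-P_{k'})x\| ,
\]
and (\ref{small}) follows.

\textbf{Step 3.} We test (\ref{small}) on operators of rank one. For $\nu\in\mathbb{Z}/3\mathbb{Z}$, let $L_\nu=G_l$, where $k\le l<k'$ and $l\equiv\nu$. The ranges of the three $L_\nu$ lie in $\K$. They are linearly independent, being annihilated by the relatively prime polynomials $\pi_l$ in $X$. The same holds for the ranges of the $L_\nu^*$.

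Take $g\in\K\cap H_+$ with $L_\nu g=0$, and $h\in\K\cap H_-$ with $L_\nu^*h=0$. Put
\[
u=g+L_{\nu-1}g,\qquad v=h-L_{\nu+1}^*h .
\]
We claim that $uv^*\in\A_{k,k'}$. Since $\tau_{\nu-1}\xi_\nu=\xi_\nu$ and $\tau_{\nu+1}\xi_\nu=0$, we have $u\otimes\xi_\nu\in\M_{k,k'}$. On the other hand, for $g'\in H_+$ and $\xi\in\C^2$, the map $v^*\otimes I$ sends $g'\otimes\xi+\Gamma_{k,k'}(g'\otimes\xi)$ to
\[
\langle L_{\nu-1}g',h\rangle\,\tau_{\nu-1}\xi+\langle L_{\nu+1}g',h\rangle\,(\tau_{\nu+1}-I)\xi .
\]
This is a multiple of $\xi_\nu$, which proves the claim.

We have
\[
\langle uv^*x,y\rangle=\langle x_--L_{\nu+1}x_+,h\rangle\,\langle g,y_++L_{\nu-1}^*y_-\rangle .
\]
Taking the supremum over unit vectors $g$ and $h$ in (\ref{small}), we get $d_\nu d'_\nu\le K_{k+2}\varepsilon$, where
\[
d_\nu=\dist(P_\K x_--L_{\nu+1}x_+,\ran L_\nu),\qquad
d'_\nu=\dist(P_\K y_++L_{\nu-1}^*y_-,\ran L_\nu^*).
\]
So for each of the three values of $\nu$, one of $d_\nu,d'_\nu$ is at most $K_{k+2}\varepsilon^{1/2}$. Hence, for some $\nu$, this bound holds either for both $d_\nu$ and $d_{\nu+1}$, or for both $d'_\nu$ and $d'_{\nu+1}$.

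In the first case, subtraction shows that $L_{\nu+2}x_+$ is within $K_{k+2}\varepsilon^{1/2}$ of $\ran L_\nu+\ran L_{\nu+1}$. In the second case, $L_{\nu+2}^*y_-$ is within that distance of $\ran L_\nu^*+\ran L_{\nu+1}^*$. The three ranges are independent and determined by $n_1,\dots,n_{k+2}$. So for some $l$ with $k\le l<k'$,
\[
\min\bigl(\|J_lx_+\|,\|J_l^*y_-\|\bigr)\le K_{k+2}\,\varepsilon^{1/2}\le n_{k+3}^{-1/4}\log n_{k+3}.
\]
But by (\ref{close}) and Lemma \ref{hankel}, both norms are at least $\frac12-Cn_k^{-1/2}$. For large $k$ this is a contradiction.
\end{proof}

\section{Applications}

We first remove the restriction on dimensions.

\medskip
\begin{proof}[Proof of Theorem \ref{thm2}]
The transitive algebra property is preserved by adjoints and by unitary equivalence, so we may assume $\dim E\ge\dim F$. If $F=\{0\}$ and $\dim E<\infty$, the property holds by \cite{Arveson,Nordgren}. If both spaces are nonzero and finite dimensional, it fails by Theorem \ref{finite}.

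Suppose $\dim E=\infty$. We use Lemma \ref{tensor} in each of three cases.

\textbf{Case 1.} $F=\{0\}$. Then $S_E$ is unitarily equivalent to $S\otimes I$ on $H^2\otimes L^2$. Use the algebra of Section 3 on the second factor.

\textbf{Case 2.} $\dim F=\infty$. Then $S_E\oplus S_F^*$ is unitarily equivalent to $I_{\ell^2}\otimes(S\oplus S^*)$. Use Theorem \ref{finite} on the second factor.

\textbf{Case 3.} $0<\dim F<\infty$. Let $X_0=S\oplus S_F^*$, acting on $H_0$. Then $S_E\oplus S_F^*$ is unitarily equivalent to
\[
(1\oplus0)\otimes X_0+(0\oplus S)\otimes I\quad\text{on}\quad(\C\oplus H^2)\otimes H_0 .
\]
Use the algebra that Theorem \ref{finite} provides for $X_0$.
\end{proof}

Together with Arveson's theorem, Theorem \ref{thm1} settles the problem for all unitary operators of multiplicity one.

\begin{corollary}
A unitary operator with a cyclic vector lies in a proper transitive algebra if and only if it is unitarily equivalent to $M_z$.
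\end{corollary}

\begin{proof}
One direction is Theorem \ref{thm1}. For the other, let $\A$ be a transitive algebra containing multiplication by $z$ on $L^2(\mu)$, where $\mu$ is not equivalent to Lebesgue measure. By the F. and M. Riesz theorem, a nonzero measure annihilating the polynomials has total variation equivalent to Lebesgue measure. So the weak$^*$ closure of the polynomials in $L^\infty(\mu)$ contains $1_\sigma L^\infty(\mu)$ for some $\sigma$ with $\mu(\sigma)>0$. (Take a Lebesgue null set carrying the singular part of $\mu$ if that part is nonzero, and $\sigma=\mathbb{T}$ otherwise.)

Thus $\A$ contains the projection $P$ onto $1_\sigma L^2(\mu)$. The algebra $P\A P$ is transitive on $\ran P$ and contains a maximal abelian selfadjoint algebra. By \cite{Arveson} it equals $B(\ran P)$. So $\A$ contains an operator of rank one. By transitivity it contains all such operators, and hence is not proper.
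\end{proof}

For a nonconstant inner function $\theta$, the dual of the compressed shift is the compression $D_\theta$ of $M_z$ to $\theta H^2\oplus\overline{zH^2}$.

\begin{corollary}
Every $D_\theta$ lies in a proper transitive algebra.
\end{corollary}

\begin{proof}
In the orthonormal basis $\dots,\bar z^2,\bar z,\theta,z\theta,\dots$, the operator $D_\theta$ is a weighted shift. All its weights are $1$ except one, which is $\overline{\theta(0)}$. So, as observed in \cite{CR}, it is similar to $M_z$ if $\theta(0)\ne0$, and unitarily equivalent to $S\oplus S^*$ otherwise. Apply Theorems \ref{thm1} and \ref{thm2}.
\end{proof}

The constructions of Sections 3 and 4 do not combine directly, and we leave the following question open.

\begin{question}
Does $S\oplus M_z$ lie in a proper transitive algebra? More generally, does $S_E\oplus S_F^*\oplus B_G$ lie in one whenever $G\neq\{0\}$?
\end{question}

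\bigskip
\noindent Mathematics Subject Classification (2020). 47A15, 47B35, 47B37, 47L10

\noindent Keywords. Transitive algebra, invariant subspace, bilateral shift, backward shift, Hankel operator.

\end{document}
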